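\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Chr}{\operatorname{Chr}}
\newcommand{\run}{\operatorname{run}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\rest}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Chromatic number and infinite connectivity]{Avoiding infinitely connected subgraphs in a graph of uncountable chromatic number}
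\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of Erd\H{o}s and Hajnal whether every graph of uncountable chromatic number has an infinitely connected subgraph. Earlier constructions exclude only the uncountable subgraphs of this kind.

We answer the problem negatively in ZFC. For every infinite cardinal $\kappa$ there is a triangle-free graph of chromatic number $\kappa^+$ with no $\kappa$-connected subgraph. It can be chosen to map homomorphically into any given graph of chromatic number greater than $\kappa$. The value $\kappa^+$ is optimal: if $\lambda>\kappa$, then every graph of chromatic number greater than $\lambda$ has a $\kappa$-connected subgraph of chromatic number greater than $\lambda$.

The construction resembles the combination of frames and black boxes that Asgharzadeh, Golshani and Shelah use for almost free modules. The new ingredient is a black box on a tree in which the whole construction restarts at every inner node.
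\end{abstract}

\maketitle

\section{Introduction}

A finite graph of large chromatic number contains a highly connected subgraph, and even one whose chromatic number is still large \cite{AKTSS}. The corresponding problem for infinite graphs goes back to the 1966 paper of Erd\H{o}s and Hajnal \cite{EH66}; see also \cite{EH85}. Call an infinite graph \emph{infinitely connected} if it cannot be disconnected by deleting finitely many vertices. In its basic form, which Thomassen \cite{T} records as a conjecture of Erd\H{o}s and Hajnal, the problem reads:
\begin{quote}
\emph{Does every graph of uncountable chromatic number contain an infinitely connected subgraph?}
\end{quote}

Two theorems point towards a positive answer. Komj\'ath \cite{K86} proved that, for each finite $n$, every uncountably chromatic graph has an $n$-connected uncountably chromatic subgraph. Thomassen \cite{T} proved that it also has an uncountably chromatic subgraph of infinite \emph{edge}-connectivity.

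The earlier negative results concern large subgraphs. Komj\'ath \cite{K88,K13} showed that ZFC does not decide whether every graph of size and chromatic number $\aleph_1$ has an infinitely connected subgraph of uncountable chromatic number. D.~Soukup \cite{S} then used ladder systems on trees to construct, in ZFC, a graph of chromatic number $\aleph_1$ with no \emph{uncountable} infinitely connected subgraph. Bowler and Pitz \cite{BP} found a short construction of such a graph. These results do not exclude countable subgraphs, and the basic problem is left open in \cite{BP}, the latest treatment known to us.

Our approach has a parallel in module theory. To realize a ring as an endomorphism ring, Asgharzadeh, Golshani and Shelah \cite{AGS} attach test modules along ladders of length $\kappa$. Their notion of a $\kappa$-frame expresses that a test module is free over each proper initial segment of its ladder, although the full ladder carries an obstruction. The first property keeps the final module almost free. The second is exploited by a prediction principle, the weak diamond or the Super Black Box of \cite{Sh}, which confronts each unwanted endomorphism with an obstruction.

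Our construction resembles this scheme, with colorings in place of endomorphisms and small separators in place of freeness. Our test object is a vertex joined to a ladder of $\kappa$ other vertices. Proper initial segments of ladders serve as separators, while a full ladder can exhaust $\kappa$ colors. Section~\ref{s3} proves the following.

\begin{theorem}\label{A}
Let $\kappa$ be an infinite cardinal. There is a graph $G$ with $2^\kappa$ vertices such that:
\begin{enumerate}
\item[(a)] $\Chr(G)=\kappa^+$;
\item[(b)] $G$ has no $\kappa$-connected subgraph;
\item[(c)] $G$ has no triangle.
\end{enumerate}
Moreover, if $K$ is any graph with $\Chr(K)>\kappa$, then some graph with $2^{|K|}$ vertices satisfies {\rm(a)--(c)} and has a homomorphism into $K$.
\end{theorem}

The case $\kappa=\aleph_0$ refutes the conjecture. By the consistency result of \cite{K88}, the number $2^{\aleph_0}$ of vertices cannot be replaced by $\aleph_1$ in ZFC. The last assertion lets us forbid short odd cycles and make all small subgraphs countably chromatic; see Corollary~\ref{cor}.

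One point has no counterpart in \cite{AGS}, and we prove our own prediction principle. The ladders in \cite{AGS} run through a fixed core. In a graph, the core and the attached vertices could simply receive disjoint sets of colors, so the rungs of our ladders must themselves be attached vertices. The obvious diagonalization looks for the next rung among the vertices joined to all previous rungs, but this produces an infinite complete graph. We instead take each rung from a new copy of the entire construction. These copies are nested to transfinite depth, so the set of colors which they use must stabilize. This yields the black box of Proposition~\ref{bb}.

The ingredients have earlier sources. Joining a new vertex to a transversal of disjoint graphs is Zykov's construction \cite{Z}. Attaching objects along the branches of a tree is the pattern of Shelah's original Black Box (see \cite{GT}). Graphs defined from ladder systems are due to Hajnal and M\'at\'e \cite{HM}, and initial segments of ladders are used as separators in \cite{S,BP}.

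It remains to ask whether a still larger chromatic number forces a $\kappa$-connected subgraph. It does, and the subgraph may be taken to have large chromatic number as well.

\begin{theorem}\label{B}
For infinite cardinals $\kappa$ and $\lambda$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\kappa<\lambda$;
\item[(b)] every graph of chromatic number $>\lambda$ has a $\kappa$-connected induced subgraph of chromatic number $>\lambda$;
\item[(c)] every graph of chromatic number $>\lambda$ has a $\kappa$-connected subgraph.
\end{enumerate}
\end{theorem}

In particular, every graph of chromatic number at least $\aleph_2$ has an infinitely connected subgraph of chromatic number at least $\aleph_2$. Thus $\aleph_1$ is the only chromatic number at which the conjecture fails. No assumption on cardinal arithmetic is needed.

Theorem~\ref{B} is proved in Section~\ref{s4}. We split a graph repeatedly along separators of size $<\kappa$, as in the theory of simplicial decompositions (see \cite{D}), and assign each vertex to one of the final pieces. A rule for choosing between the two sides of a separation ensures that each piece contains at most $\kappa$ vertices assigned elsewhere. An argument with elementary submodels, of the kind surveyed in \cite{LS}, then shows that the edges between vertices assigned to different pieces form a graph of chromatic number at most $\kappa^+$.

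\section{Conventions}

We collect here the terminology on graphs and sequences that we need. We work in ZFC. Graphs are undirected, and they have no loops unless we say otherwise. The vertex set of $G$ is $V(G)$, and $|G|=|V(G)|$. Subgraphs need not be induced. We write $G[U]$ for the subgraph induced on $U$, and $G-X$ for $G[V(G)\setminus X]$.

\begin{definition}
Let $G$ be a graph and $\kappa$ an infinite cardinal.
\begin{enumerate}
\item[(i)] A coloring of $V(G)$ is \emph{proper} if adjacent vertices get different colors. The \emph{chromatic number} $\Chr(G)$ is the least cardinal $\lambda$ for which there is a proper coloring $V(G)\to\lambda$.
\item[(ii)] $G$ is \emph{$\kappa$-connected} if $|G|\geq\kappa$ and $G-X$ is connected whenever $|X|<\kappa$. So $\aleph_0$-connected means infinitely connected.
\item[(iii)] A \emph{homomorphism} from $G$ into a graph $K$ is a map $V(G)\to V(K)$ sending adjacent vertices to adjacent vertices.
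\end{enumerate}
\end{definition}

\begin{notation}
The length of a sequence $s$ is $\lg(s)$. We write $s\unlhd t$ if $s$ is an initial segment of $t$, possibly equal to $t$. The longest common initial segment of $s$ and $t$ is $s\wedge t$, and $s\cat\xi$ is $s$ followed by the single entry $\xi$.
\end{notation}

The following result on shift graphs is used only in Corollary~\ref{cor}.

\begin{fact}[Erd\H{o}s--Hajnal \cite{EH66,EH68}]\label{shift}
Let $1\leq n<\omega$ and let $\nu$ be an ordinal. Let $\mathrm{Sh}_n(\nu)$ be the graph on the increasing $(n+1)$-tuples from $\nu$ in which $(\alpha_0,\dots,\alpha_n)$ is joined to $(\alpha_1,\dots,\alpha_{n+1})$ whenever $\alpha_0<\dots<\alpha_{n+1}$. Then $\mathrm{Sh}_n(\nu)$ has no odd cycle of length at most $2n+1$, and its chromatic number is countable if and only if $|\nu|\leq\beth_n$.
\end{fact}

\section{A black box and a counterexample}\label{s3}

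This section leads up to Theorem~\ref{main1}, which contains both assertions of Theorem~\ref{A}. To treat them together we allow loops in the target graph.

\begin{hypothesis}\label{hyp}
We fix the following:
\begin{enumerate}
\item[(a)] an infinite cardinal $\kappa$;
\item[(b)] a graph $K$, possibly with loops, such that for every $d:V(K)\to\kappa$ there are adjacent vertices $k,k'$, possibly equal, with $d(k)=d(k')$;
\item[(c)] the cardinals $\mu=\kappa+|K|$ and $\Lambda=2^\mu$.
\end{enumerate}
\end{hypothesis}

For the problem of Erd\H{o}s and Hajnal it is enough to take $\kappa=\aleph_0$ and to let $K$ be one vertex with a loop. In that case the labels below can be ignored.

\begin{definition}\label{tree}
Let $s$ be a sequence of length $<\mu^+$ with entries in $\Lambda$.
\begin{enumerate}
\item[(i)] The \emph{run} of $s$ is the final segment
\[
\run(s)=\{\alpha<\lg(s): s(\beta)\neq0\text{ whenever }\alpha\leq\beta<\lg(s)\}.
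\]
\item[(ii)] $\cT$ is the set of those $s$ for which $\run(s\rest\alpha)$ has order type $<\kappa$ for every $\alpha<\lg(s)$.
\item[(iii)] A node $s\in\cT$ is \emph{inner} if $\run(s)$ has order type $<\kappa$, and \emph{terminal} otherwise. It is \emph{fresh} if $\run(s)=\emptyset$.
\item[(iv)] $V$ is the set of terminal nodes, and $W_s=\{v\in V:s\unlhd v\}$ for $s\in\cT$.
\end{enumerate}
\end{definition}

The run of a terminal node has order type exactly $\kappa$, and a terminal node has no proper extension in $\cT$. If $s$ is inner, then so is $s\cat\xi$ for each $\xi<\Lambda$, and $W_s$ is the disjoint union of the sets $W_{s\cat\xi}$. Each $W_s$ is nonempty, since we may append nonzero entries until the run has order type $\kappa$. As $\Lambda^\mu=\Lambda$, we have $|\cT|=|V|=\Lambda$.

In the next construction a nonzero entry adds a rung to the current ladder, and the entry $0$ discards that ladder and starts again.

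\begin{construction}\label{con}
\begin{enumerate}
\item[(a)] For each inner node $s$ fix a surjection
\[
\Lambda\setminus\{0\}\longrightarrow W_{s\cat0}\times V(K),
\qquad
\xi\longmapsto\bigl(p(s,\xi),\ell(s,\xi)\bigr).
\]
\item[(b)] For $s\in\cT$ define the \emph{ladder} $L_s$ and the \emph{block} $B_s$ by
\[
L_s=\{p(s\rest\alpha,s(\alpha)):\alpha\in\run(s)\},
\qquad B_s=W_s\cup L_s.
\]
\item[(c)] Let $v\in V$, and let $\langle\alpha_i:i<\kappa\rangle$ list $\run(v)$ increasingly. The \emph{$i$-th rung} and the \emph{label} of $v$ are
\[
p_i(v)=p(v\rest\alpha_i,v(\alpha_i)),
\qquad
\pi(v)=\ell(v\rest\alpha_0,v(\alpha_0)).
\]
Thus $L_v=\{p_i(v):i<\kappa\}$.
\item[(d)] For $v,u\in V$ write $v\to u$ if $u\in L_v$ and $\pi(u)$ is adjacent to $\pi(v)$ in $K$. The graph $G$ has vertex set $V$, and its edges are the pairs $\{v,u\}$ with $v\to u$.
\end{enumerate}
\end{construction}

If $\alpha\in\run(s)$, then every member of $W_{(s\rest\alpha)\cat0}$ differs from $s$ for the first time at $\alpha$. Hence
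\begin{equation}\label{disj}
\text{the sets $W_s$ and $W_{(s\rest\alpha)\cat0}$, $\alpha\in\run(s)$, are pairwise disjoint.}
\end{equation}
In particular $L_s\cap W_s=\emptyset$, so $G$ has no loops. By definition $\pi$ is a homomorphism from $G$ into $K$. For inner $s$ we have $|L_s|<\kappa$ and
\begin{equation}\label{succ}
L_{s\cat0}=\emptyset,
\qquad
L_{s\cat\xi}=L_s\cup\{p(s,\xi)\}\subseteq L_s\cup W_{s\cat0}
\quad(\xi\neq0).
\end{equation}

We first describe the edges inside a block. Clause (iii) below plays the role that freeness over initial segments plays in a frame.

\begin{lemma}\label{blocks}
Let $s\in\cT$.
\begin{enumerate}
\item[(i)] If $v\in W_s$ and $v\to u$, then $u\in B_s$.
\item[(ii)] If $v,u\in B_s$ and $v\to u$, then $v\in W_s$.
\item[(iii)] Let $s$ be inner and $0<\xi<\Lambda$. If $w\in W_{s\cat\xi}$ is adjacent to $w'\in B_s$, then $w'\in B_{s\cat\xi}$.
\item[(iv)] If $\lg(s)$ is a limit ordinal, then $\bigcap_{\alpha<\lg(s)}B_{s\rest\alpha}\subseteq B_s$.
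\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $u=p(v\rest\alpha,v(\alpha))$ with $\alpha\in\run(v)$. If $\alpha\geq\lg(s)$, then $s\unlhd v\rest\alpha\unlhd u$, so $u\in W_s$. If $\alpha<\lg(s)$, then $\alpha\in\run(s)$, so $u\in L_s$.

(ii) Suppose that $v\in L_s$. Then $v\in W_t$, where $t=(s\rest\alpha)\cat0$ for some $\alpha\in\run(s)$. Since $L_t=\emptyset$, clause (i) gives $u\in W_t$. By \eqref{disj} we have $W_t\cap B_s=\{v\}$. So $u=v$, which is impossible.

(iii) If $w\to w'$, apply (i) to $s\cat\xi$. Suppose that $w'\to w$. By (ii), $w'\in W_{s\cat\zeta}$ for some $\zeta<\Lambda$. By (i), $w\in W_{s\cat\zeta}\cup L_{s\cat\zeta}$. By \eqref{succ} the set $L_{s\cat\zeta}$ is contained in $L_s\cup W_{s\cat0}$, which misses $W_{s\cat\xi}$. Hence $w\in W_{s\cat\zeta}$ and $\zeta=\xi$.

(iv) Let $v$ belong to the intersection but not to $W_s$. For all sufficiently large $\alpha<\lg(s)$ we have $v\notin W_{s\rest\alpha}$, and therefore $v=p(s\rest\beta,s(\beta))$ for some $\beta\in\run(s\rest\alpha)$. This $\beta$ is the first place where $v$ differs from $s$, so it does not depend on $\alpha$. It follows that $\beta\in\run(s)$ and $v\in L_s$.
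\end{proof}

\begin{proposition}\label{noconn}
The graph $G$ has no $\kappa$-connected subgraph and no triangle.
\end{proposition}

\begin{proof}
Suppose that $H\subseteq G$ is $\kappa$-connected or is a triangle. In either case $H$ has at least three vertices, and $H-X$ is connected or empty whenever $|X|<\kappa$. Fix an edge $\{v,u\}$ of $H$ with $v\to u$. We show by induction on $\alpha\leq\lg(v)$ that
\[
V(H)\subseteq B_{v\rest\alpha}.
\]
For $\alpha=0$ the right side is $V$. Limit stages follow from Lemma~\ref{blocks}(iv). So let $\alpha<\lg(v)$, put $s=v\rest\alpha$, and assume $V(H)\subseteq B_s$. The node $s$ is inner, and there are two cases.

Suppose that $H$ meets $W_{s\cat\xi}$ for some $\xi\neq0$. Since $|L_{s\cat\xi}|<\kappa$, the graph $H-L_{s\cat\xi}$ is connected, and it still meets $W_{s\cat\xi}$. By Lemma~\ref{blocks}(iii), none of its edges leaves $W_{s\cat\xi}$. Hence $V(H)\subseteq B_{s\cat\xi}$.

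Otherwise $V(H)\subseteq L_s\cup W_{s\cat0}$. Let $\{w,w'\}$ be an edge of $H$ with $w\to w'$. Then $w\in W_{s\cat0}$ by Lemma~\ref{blocks}(ii), and so $w'\in B_{s\cat0}$ by Lemma~\ref{blocks}(i). As $H$ has no isolated vertices, $V(H)\subseteq B_{s\cat0}$.

In both cases $V(H)\subseteq B_{s\cat\xi}$ for some $\xi<\Lambda$. Lemma~\ref{blocks}(ii), applied to $s\cat\xi$ and to $v\to u$, gives $v\in W_{s\cat\xi}$. Thus $s\cat\xi=v\rest(\alpha+1)$, which completes the induction.

For $\alpha=\lg(v)$ we obtain $V(H)\subseteq\{v\}\cup L_v$. By Lemma~\ref{blocks}(ii) there is no edge inside $L_v$. So $H-\{v\}$ has at least two vertices and no edges, a contradiction.
\end{proof}

We turn to the prediction principle. It says that, for a suitable set of colors, every sequence of these colors appears along the ladder of a vertex whose own color is again in the set.

\begin{proposition}[Black box]\label{bb}
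Let $f:V\to\Theta$, where $|\Theta|\leq\mu$. There is a nonempty set $I\subseteq\Theta$ such that for every $k\in V(K)$ and every sequence $\langle e_i:i<\kappa\rangle$ of elements of $I$ there is $v\in V$ with
\[
\pi(v)=k,\qquad f(v)\in I,\qquad f(p_i(v))=e_i\quad(i<\kappa).
\]
\end{proposition}

\begin{proof}
Put $I_s=f[W_s]$. Then $I_s\neq\emptyset$, and $s\unlhd t$ implies $I_t\subseteq I_s$. We claim that there is a fresh node $s$ such that
\begin{equation}\label{stable}
I_t=I_s\quad\text{for every fresh $t$ with $s\unlhd t$.}
\end{equation}

Assume not. We build a strictly increasing chain $\langle s_j:j<\mu^+\rangle$ of fresh nodes. Let $s_0$ be the empty sequence, and let $s_{j+1}$ be a fresh extension of $s_j$ with $I_{s_{j+1}}\subsetneq I_{s_j}$. At a limit $j<\mu^+$ put $s_j=\bigcup_{i<j}s_i$. Its length is below $\mu^+$ by regularity, and its proper initial segments are inner, so $s_j\in\cT$. Each $s_{i+1}$, being fresh, has an entry $0$ in the interval $[\lg(s_i),\lg(s_{i+1}))$. Hence the zeros of $s_j$ are cofinal, and $s_j$ is fresh. We have produced a strictly decreasing sequence of $\mu^+$ subsets of $\Theta$, contrary to $|\Theta|\leq\mu$.

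Fix $s$ as in \eqref{stable} and put $I=I_s$. Given $k$ and $\langle e_i:i<\kappa\rangle$, we choose nonzero $\xi_i<\Lambda$ by recursion on $i<\kappa$. Let $t_i$ be $s$ followed by $\langle\xi_j:j<i\rangle$. Its run has order type $i$, so it is an inner node, and $t_i\cat0$ is a fresh extension of $s$. By \eqref{stable} there is $u_i\in W_{t_i\cat0}$ with $f(u_i)=e_i$. Choose $\xi_i\neq0$ such that
\[
p(t_i,\xi_i)=u_i,\qquad \ell(t_i,\xi_i)=k.
\]
Let $v$ be $s$ followed by $\langle\xi_i:i<\kappa\rangle$. Then $v$ is terminal, $\pi(v)=k$, and $p_i(v)=u_i$ for all $i<\kappa$. Finally $v\in W_s$, so $f(v)\in I$.
\end{proof}

The two propositions now combine to give the counterexample.

\begin{theorem}\label{main1}
Under Hypothesis~\ref{hyp}, the graph $G$ has $2^\mu$ vertices, has a homomorphism into $K$, contains no triangle and no $\kappa$-connected subgraph, and satisfies $\Chr(G)=\kappa^+$.
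\end{theorem}

\begin{proof}
Only the chromatic number remains to be computed. Let $c:V\to\kappa$. Apply Proposition~\ref{bb} to the map $f(v)=(\pi(v),c(v))$, obtaining a nonempty set $I\subseteq V(K)\times\kappa$.

For $k\in V(K)$ and $i<\kappa$ choose $e^k_i\in I$ as follows. If $I$ contains a pair $(k',i)$ with $k'$ adjacent to $k$, let $e^k_i$ be such a pair. Otherwise let $e^k_i$ be any member of $I$. For each $k$ the black box gives a vertex $v_k$ with
\[
\pi(v_k)=k,\qquad (k,c(v_k))\in I,\qquad f(p_i(v_k))=e^k_i\quad(i<\kappa).
\]
Apply Hypothesis~\ref{hyp}(b) to the map $k\mapsto c(v_k)$. There are adjacent $k,k'$ and $i<\kappa$ with $c(v_k)=c(v_{k'})=i$. Then $(k',i)\in I$, so $e^k_i$ was chosen by the first alternative. Hence the rung $u=p_i(v_k)$ has color $i$, and its label is adjacent to $k$. Therefore $v_k\to u$ and $c(v_k)=c(u)$, so $c$ is not proper.

This proves $\Chr(G)>\kappa$. Since $G$ has no $\kappa$-connected subgraph, the inequality $\Chr(G)\leq\kappa^+$ follows from Theorem~\ref{main2} below, whose proof does not use this section.
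\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For the first assertion, apply Theorem~\ref{main1} to a single vertex with a loop; then $\mu=\kappa$. For the second, apply it to the given graph $K$; then $\mu=|K|$.
\end{proof}

The next consequence is an analogue of almost freeness for our graphs.

\begin{corollary}\label{cor}
Let $1\leq n<\omega$. There is a graph of chromatic number $\aleph_1$ which has no infinitely connected subgraph and no odd cycle of length at most $2n+1$, and in which every subgraph with at most $\beth_n$ vertices is countably chromatic.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{A} with $\kappa=\aleph_0$ and $K=\mathrm{Sh}_n(\beth_n^+)$, using Fact~\ref{shift}. The image in $K$ of an odd cycle is a closed walk of odd length, and so it contains an odd cycle which is no longer than the original one. The image of a set of at most $\beth_n$ vertices involves at most $\beth_n$ ordinals. It therefore has a proper coloring with countably many colors, which pulls back along the homomorphism.
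\end{proof}

\section{Connectivity via a tree of separations}\label{s4}

We deduce Theorem~\ref{B} from the following decomposition theorem, which applies to every graph. The notation of Section~\ref{s3} is no longer in force.

\begin{theorem}\label{main2}
Let $G$ be a graph and $\kappa$ an infinite cardinal. There are a partition of $V(G)$ and a well-ordering of $V(G)$ such that:
\begin{enumerate}
\item[(a)] each class has size $<\kappa$ or is contained in a $\kappa$-connected induced subgraph of $G$;
\item[(b)] each vertex has at most $\kappa$ earlier neighbors outside its own class.
\end{enumerate}
Consequently, if $\lambda>\kappa$ is a cardinal and every $\kappa$-connected induced subgraph of $G$ has chromatic number at most $\lambda$, then $\Chr(G)\leq\lambda$.
\end{theorem}

\begin{proof}
Write $V=V(G)$ and fix an auxiliary well-ordering $<^*$ of $V$. The argument has four steps.

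\medskip
\noindent\textit{Step 1: the tree of separations.}

By recursion on length we define a tree $\cS$ of binary sequences, with a set $A_s\subseteq V$ for each $s\in\cS$. Put $A_\emptyset=V$. A sequence $s$ of limit length belongs to $\cS$ if all its proper initial segments do, and then $A_s=\bigcap_{\alpha<\lg(s)}A_{s\rest\alpha}$.

A node $s$ is a \emph{leaf} if $|A_s|<\kappa$ or $G[A_s]$ is $\kappa$-connected. Leaves have no successors. If $s$ is not a leaf, then some set $X_s\subseteq A_s$ of size $<\kappa$ disconnects $G[A_s]$. So $A_s$ is the union of two proper subsets, called the \emph{sides}, which intersect in $X_s$ and are such that every edge of $G[A_s]$ lies within a side. We put $s\cat0$ and $s\cat1$ into $\cS$, and name the sides $A_{s\cat0}$ and $A_{s\cat1}$ by the rule $(\ast)$ below. For $i<2$ and adjacent $x,y\in A_s$ we then have
\begin{equation}\label{edge}
y\in A_{s\cat i}\setminus X_s\ \Longrightarrow\ x\in A_{s\cat i}.
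\end{equation}

To state the rule, define for every node $s$ the set of its \emph{guests},
\[
F_s=A_s\cap\bigcup\{X_{s\rest\alpha}:\alpha<\lg(s),\ s(\alpha)=1\}.
\]
The \emph{entry time} of $x\in F_s$ is the least $\alpha$ with $s(\alpha)=1$ and $x\in X_{s\rest\alpha}$. We well-order $F_s$ by entry time, breaking ties by $<^*$. All this depends only on choices made at proper initial segments of $s$. The rule is:
\begin{quote}
$(\ast)$ If $|F_s|\geq\kappa$ and one side contains the first $\kappa$ elements of $F_s$, then that side is $A_{s\cat0}$.
\end{quote}
At most one side can have this property, because $|X_s|<\kappa$. When $(\ast)$ does not apply, the sides are named arbitrarily. The sets $A_s$ decrease strictly along branches, so $\cS$ is a set and each maximal branch ends in a leaf.

Given $x\in V$, start at the root, pass from $s$ to $s\cat0$ if $x\in A_{s\cat0}$ and to $s\cat1$ otherwise, and take unions at limits. This path ends in a leaf $h(x)$, and $x\in A_{h(x)}$. Suppose that $x\in A_s$ and that the path of $x$ passes through $s\rest\alpha$, where $\alpha<\lg(s)$. It turns away from $s$ at this point exactly when $s(\alpha)=1$ and $x\in X_{s\rest\alpha}$. Hence
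\begin{equation}\label{home}
s\unlhd h(x)\iff x\in A_s\setminus F_s.
\end{equation}
Our partition consists of the nonempty fibers of $h$. It satisfies (a) by the definition of a leaf.

\medskip
\noindent\textit{Step 2: counting the guests.}

\begin{claim}\label{guests}
$|F_s|\leq\kappa$ for every $s\in\cS$.
\end{claim}

\begin{proof}
Let $s$ be a counterexample of least length $\delta$. A successor step adds fewer than $\kappa$ guests, so $\delta$ is a limit ordinal. For $\alpha<\delta$, the set $F_s\cap F_{s\rest\alpha}$ consists of the members of $F_s$ with entry time $<\alpha$. These sets increase with $\alpha$, have size at most $\kappa$, and cover $F_s$. Therefore $\cf(\delta)>\kappa$.

Let $Z$ be the set of the first $\kappa$ elements of $F_s$, and choose $\alpha<\delta$ with $Z\subseteq F_{s\rest\alpha}$. Each member of $F_{s\rest\alpha}\setminus F_s$ lies outside $A_s$, and so outside $A_{s\rest\beta}$ for some $\beta<\delta$. There are at most $\kappa$ such members, so one $\beta\in[\alpha,\delta)$ serves for all of them.

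Now let $\beta\leq\gamma<\delta$. The members of $F_{s\rest\gamma}$ with entry time $<\alpha$ form the set
\[
F_{s\rest\alpha}\cap A_{s\rest\gamma}=F_{s\rest\alpha}\cap F_s.
\]
This is an initial segment of both $F_{s\rest\gamma}$ and $F_s$, ordered in the same way in both, and it contains $Z$. So $Z$ is also the set of the first $\kappa$ elements of $F_{s\rest\gamma}$. Since $Z\subseteq A_s\subseteq A_{s\rest(\gamma+1)}$, the rule $(\ast)$ gives $s(\gamma)=0$.

Thus no member of $F_s$ has entry time $\geq\beta$. Hence $F_s\subseteq F_{s\rest\beta}$, which contradicts the minimality of $\delta$.
\end{proof}

\medskip
\noindent\textit{Step 3: neighbors in an elementary submodel.}

Let $G'$ be the graph on $V$ whose edges are the edges $\{x,y\}$ of $G$ with $h(x)\neq h(y)$. Fix a sufficiently large regular cardinal $\vartheta$. Call $M\prec(H(\vartheta),\in)$ \emph{suitable} if $\kappa+1\subseteq M$ and $M$ contains $G$, $\cS$, $h$ and the maps $s\mapsto A_s$, $s\mapsto X_s$, $s\mapsto F_s$. Every element of a suitable $M$ which has size at most $\kappa$ is a subset of $M$. So for $s\in\cS\cap M$ we have $F_s\subseteq M$ by Claim~\ref{guests}, and also $X_s\subseteq M$ if $s$ is not a leaf.

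\begin{claim}\label{few}
If $M$ is suitable and $y\in V\setminus M$, then $y$ has at most $\kappa$ $G'$-neighbors in $M$.
\end{claim}

\begin{proof}
Let $Y$ be the set of these neighbors, and put
\[
C=\{s\in\cS\cap M:y\in A_s\}.
\]
If $s\in C$, then $y\notin F_s$, so $s\unlhd h(y)$ by \eqref{home}. Hence $s^*=\bigcup C$ is an initial segment of $h(y)$, and $A_{s^*}=\bigcap_{s\in C}A_s$.

We first show that $Y\subseteq A_{s^*}$. Suppose that $x\in Y$, $s\in C$ and $x\notin A_s$. The shortest initial segment $s'$ of $s$ with $x\notin A_{s'}$ has the form $t\cat i$. It is definable from $s$ and $x$, so $t\in M$ and $y\notin X_t$. Now $x\in A_t$ and $y\in A_{t\cat i}\setminus X_t$. By \eqref{edge} we get $x\in A_{t\cat i}$, a contradiction.

In view of Claim~\ref{guests} it remains to bound $Y'=Y\setminus F_{s^*}$. By \eqref{home},
\begin{equation}\label{below}
s^*\unlhd h(x)\qquad(x\in Y').
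\end{equation}
Let $x\in Y'$. Then $y\notin A_{h(x)}$. For otherwise the leaf $h(x)$ would belong to $C$ and hence equal $h(y)$, whereas $\{x,y\}$ is an edge of $G'$. By continuity at limits there is a longest initial segment $r_x$ of $h(x)$ with $y\in A_{r_x}$, and it is a proper one. Let $i<2$ satisfy $r_x\cat i\unlhd h(x)$. Then $x\in A_{r_x\cat i}$ and $y\notin A_{r_x\cat i}$. By \eqref{edge}, $x$ belongs to the other side as well. Thus
\[
x\in X_{r_x}.
\]

Finally, we show that $r_x$ does not depend on $x\in Y'$. Let $x,x'\in Y'$. We may assume that $h(x)\neq h(x')$. The node $t=h(x)\wedge h(x')$ belongs to $M$ and is not a leaf. If $y\in A_t$, then $t\cat i\in C$ for some $i<2$. By \eqref{below}, $t\cat i$ is then a common initial segment of $h(x)$ and $h(x')$, which is impossible. So $y\notin A_t$. Hence both $r_x$ and $r_{x'}$ equal the longest initial segment $r$ of $t$ with $y\in A_r$.

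Therefore $Y'$ is empty or is contained in a single set $X_r$, and $|Y'|<\kappa$.
\end{proof}

\medskip
\noindent\textit{Step 4: the well-ordering and the coloring.}

We show by induction on $\nu=|U|$ that every $U\subseteq V$ has a well-ordering in which each vertex has at most $\kappa$ earlier $G'$-neighbors. For $\nu\leq\kappa$ any well-ordering will do. For $\nu>\kappa$ choose an increasing continuous chain $\langle M_j:j<\nu\rangle$ of suitable models which covers $U$ and satisfies $|M_j|\leq\kappa+|j|<\nu$. The sets
\[
U\cap M_0,\qquad U\cap(M_{j+1}\setminus M_j)\quad(j<\nu)
\]
partition $U$. Order each of them by the induction hypothesis, and place them one after another. A vertex of $U\cap(M_{j+1}\setminus M_j)$ has at most $\kappa$ earlier $G'$-neighbors in this set, and at most $\kappa$ in $M_j$ by Claim~\ref{few}. This completes the induction, and the case $U=V$ gives (b).

Coloring greedily along this well-ordering, we obtain a proper coloring $c':V\to\kappa^+$ of $G'$. Let $\lambda$ be as in the last assertion of the theorem. By (a) there is $c'':V\to\lambda$ which is proper on each class of the partition. Every edge of $G$ lies within a class or belongs to $G'$. So $x\mapsto(c'(x),c''(x))$ is a proper coloring of $G$ with $\kappa^+\cdot\lambda=\lambda$ colors.
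\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The implication (a)$\Rightarrow$(b) is the last assertion of Theorem~\ref{main2}, and (b)$\Rightarrow$(c) is trivial. If $\lambda\leq\kappa$, then the graph of Theorem~\ref{A} has chromatic number $\kappa^+>\lambda$ and no $\kappa$-connected subgraph. This proves (c)$\Rightarrow$(a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKTSS} N. Alon, D. Kleitman, C. Thomassen, M. Saks and P. Seymour, \emph{Subgraphs of large connectivity and chromatic number in graphs of large chromatic number}, J. Graph Theory \textbf{11} (1987), 367--371.

\bibitem{AGS} M. Asgharzadeh, M. Golshani and S. Shelah, \emph{Representing a ring as the endomorphism ring of an abelian group}, arXiv:2609.06577 (2026).

\bibitem{BP} N. Bowler and M. Pitz, \emph{A note on uncountably chromatic graphs}, Electron. J. Combin. \textbf{32} (2025).

\bibitem{D} R. Diestel, \emph{Graph Decompositions: A Study in Infinite Graph Theory}, Oxford University Press, 1990.

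\bibitem{EH66} P. Erd\H{o}s and A. Hajnal, \emph{On chromatic number of graphs and set-systems}, Acta Math. Acad. Sci. Hungar. \textbf{17} (1966), 61--99.

\bibitem{EH68} P. Erd\H{o}s and A. Hajnal, \emph{On chromatic number of infinite graphs}, in: Theory of Graphs (Tihany, 1966), Academic Press, 1968, 83--98.

\bibitem{EH85} P. Erd\H{o}s and A. Hajnal, \emph{Chromatic number of finite and infinite graphs and hypergraphs}, Discrete Math. \textbf{53} (1985), 281--285.

\bibitem{GT} R. G\"obel and J. Trlifaj, \emph{Approximations and Endomorphism Algebras of Modules}, 2nd ed., de Gruyter, 2012.

\bibitem{HM} A. Hajnal and A. M\'at\'e, \emph{Set mappings, partitions, and chromatic numbers}, in: Logic Colloquium '73, North-Holland, 1975, 347--379.

\bibitem{K86} P. Komj\'ath, \emph{Connectivity and chromatic number of infinite graphs}, Israel J. Math. \textbf{56} (1986), 257--266.

\bibitem{K88} P. Komj\'ath, \emph{Consistency results on infinite graphs}, Israel J. Math. \textbf{61} (1988), 285--294.

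\bibitem{K13} P. Komj\'ath, \emph{A note on chromatic number and connectivity of infinite graphs}, Israel J. Math. \textbf{196} (2013), 499--506.

\bibitem{Sh} S. Shelah, \emph{Super black boxes revisited}, arXiv:2602.09592 (2026).

\bibitem{S} D. T. Soukup, \emph{Trees, ladders and graphs}, J. Combin. Theory Ser. B \textbf{115} (2015), 96--116.

\bibitem{LS} L. Soukup, \emph{Elementary submodels in infinite combinatorics}, Discrete Math. \textbf{311} (2011), 1585--1598.

\bibitem{T} C. Thomassen, \emph{Infinitely connected subgraphs in graphs of uncountable chromatic number}, Combinatorica \textbf{37} (2017), 785--793.

\bibitem{Z} A. A. Zykov, \emph{On some properties of linear complexes} (Russian), Mat. Sbornik N.S. \textbf{24(66)} (1949), 163--188.

\end{thebibliography}

\end{document}
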